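\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oT}{\overline{T}}

\begin{document}

\title[The generalized Nash problem for smooth surface germs]
{An explicit solution of the generalized Nash problem for smooth surface germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the arcs in the maximal divisorial set of a divisorial valuation centered at a smooth point of a surface. It follows that the inclusion of two such sets is decided by an explicit inequality involving a multiplicity, a contact exponent and a log discrepancy. The criterion holds in characteristic zero, and in characteristic $p$ above an explicit bound which is asymptotically optimal. In every positive characteristic there are inclusions which are not combinatorial.
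\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to answer the \emph{generalized Nash problem} for smooth surface germs by a closed formula, and to study the characteristics in which the answer is valid.

Let $k$ be an algebraically closed field of characteristic $p\geq 0$, and let $E$ be a prime divisor over the origin of $\mathbb A^2_k$, with valuation $\nu_E$. For $q\geq1$, denote by $\Cont^q(E)$ the set of arcs whose lifting to the minimal model of $E$ meets $E$ with multiplicity $q$, at a smooth point of the exceptional divisor. Its Zariski closure is the \emph{maximal divisorial set} of $q\nu_E$. We write $\oN_E:=\overline{\Cont^1(E)}$. An inclusion $\oN_F\subset\oN_E$ is called a \emph{Nash adjacency}. Ishii \cite{Ish} posed the following problem:

\medskip
\emph{For which pairs $(E,F)$ does the Nash adjacency $\oN_F\subset\oN_E$ hold?}
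\medskip

The inequality $\nu_E\leq\nu_F$ is necessary \cite{Ple}. Ishii showed that it is sufficient when $E$ is toric, but not in general. The computation of codimensions in \cite{ELM} gives a second obstruction. The main theorem of Fern\'andez de Bobadilla, Pe Pereira and Popescu-Pampu \cite{FPP}, which builds on \cite{Bob}, states that over $\CC$ the answer depends only on the combinatorial type of $(E,F)$. Its proof is topological, and it does not say which types are adjacent. The problem has also been studied for invariant valuations under group actions \cite{Doc,BLM}, and the related embedded Nash problem for plane branches is solved in \cite{BBLFP}.

Let $m_E$ be the multiplicity of the curvettas of $E$, let $a_E$ be its log discrepancy, and put $b_E:=a_E-m_E$. If $p\nmid m_E$, then in suitable coordinates the general curvettas of $E$ have Puiseux expansions
\[
y=\varphi(x)+c\,x^{b_E/m_E}+\cdots,
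\]
where $c$ varies and $\varphi$ is a fixed finite sum of terms with non-integral exponents between $1$ and $b_E/m_E$. The divisor $E$ is \emph{toric} if $\varphi=0$. Otherwise we denote by $\alpha$ the lowest exponent of $\varphi$, which is the first characteristic exponent of the curvettas. The \emph{contact exponent} $\kappa(E,F)\geq1$ is the order of coincidence of the Puiseux series of general curvettas of $E$ and $F$ (see Subsection \ref{sec:div}). Our main result is:

\begin{theo}\label{theo:div}
Let $E,F$ be prime divisors over the origin and put $\kappa=\kappa(E,F)$. Assume that $p=0$ or $p>m_Eb_E$.
\begin{enumerate}
\item If $E$ is toric, then $\oN_F\subset\oN_E$ if and only if $m_F\,\kappa\geq b_E$.
\item If $E$ is not toric, then $\oN_F\subset\oN_E$ if and only if
\[
m_F\Big(\kappa+\min\Big\{1,\frac{\kappa}{\alpha}\Big\}\Big)>a_E,
\qquad\text{or}\qquad m_F=m_E\ \text{ and }\ \kappa=\frac{b_E}{m_E}.
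\]
\end{enumerate}
\end{theo}

Part (1) is Ishii's case. All the numbers in the statement are combinatorial, so the theorem of \cite{FPP} follows, now also for $p>m_Eb_E$. Notice that $F$ enters only through two numbers.

In fact we describe every maximal divisorial set arc by arc. For an arc $\gamma=(x(t),y(t))$, put
\[
M(\gamma):=\ord x(t),\qquad D(\gamma):=\max\ \ord\big(y(t)-\varphi(x(t))\big),
\]
where the maximum is taken over the determinations of $\varphi(x(t))$.

\begin{theo}\label{theo:arc}
Put $e=q\,m_E$ and $\beta=q\,b_E$, and assume that $p=0$ or $p>e\beta$. An arc $\gamma$ belongs to $\overline{\Cont^q(E)}$ if and only if $M(\gamma)\geq e$ and at least one of the following conditions holds:
\begin{enumerate}[(a)]
\item $D(\gamma)\geq\beta$;
\item $E$ is not toric and $D(\gamma)+\min\{M(\gamma),D(\gamma)/\alpha\}>e+\beta$.
\end{enumerate}
\end{theo}

This settles the two conjectures of \cite{FPP}. The second one is true. The first one is false in general, but it is true for the first infinitely near point, where we compute the integer it asks for (Subsection \ref{sec:conj}).

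The hypothesis on the characteristic cannot be removed, even from the qualitative theorem of \cite{FPP}, and our bound is asymptotically optimal:

\begin{theo}\label{theo:p}
Assume that $p>0$.
\begin{enumerate}
\item There are prime divisors $E,F,F'$ such that $(E,F)$ and $(E,F')$ have the same combinatorial type, $\oN_F\subset\oN_E$ and $\oN_{F'}\not\subset\oN_E$.
\item If $p\geq53$, there is a prime divisor $E$ with $m_E=2$ and $m_Eb_E<p+8\sqrt p+13$ for which the conclusion of Theorem \ref{theo:arc} is false, with $q=1$.
\end{enumerate}
\end{theo}

We do not describe the sets $\overline{\Cont^q(E)}$ for $0<p\leq e\beta$.

In Section \ref{sec:nec} we obtain the necessity of the conditions of Theorem \ref{theo:arc} from a concavity property of wedges. The closest earlier result we know is due to Borodzik \cite{Bor}. When $\varphi$ has a single term, whose coefficient is allowed to vary, he used the Wronskian $x\dot y-\alpha\dot xy$ to prove an inequality of the form $M+D\geq e+\beta$. He also gave a partial converse and a weaker bound for several terms. We apply a Wronskian of this kind at every scale of the wedge. Estimates of Riemann--Hurwitz type for wedges also underlie the proofs of Nash's conjecture for surfaces in \cite{FP,dFD}. In Section \ref{sec:suf} we prove the sufficiency by constructing wedges out of Zannier's extremal polynomials \cite{Zan}, which generalize those attaining Davenport's bound for $\deg(f^3-g^2)$ \cite{Dav,Sto}. Section \ref{sec:cons} contains the consequences and the examples.

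\section{Background and terminology}\label{sec:back}

In this section we express maximal divisorial sets in terms of Puiseux series and fix the notation used in the proofs.

An \emph{arc} is a pair of series in $tk[[t]]$. Maximal divisorial sets are stable under reparametrization. They are inverse images of closed sets of jets, so their inclusions can be tested on arcs defined over $k$. When $p=0$, every positive integer is regarded as prime to $p$.

\subsection{Charts of a prime divisor}

The next lemma is classical over $\CC$ (compare \cite[Chapter 4]{FJ}).

\begin{lem}\label{lem:chart}
Let $E$ be a prime divisor such that $r=\nu_E(x)$ is prime to $p$. There are $b\geq1$ and $\psi_E\in\xi k[\xi]$ of degree less than $b$ such that $\nu_E$ is the order in $\xi$ after the substitution
\begin{equation}\label{eq:chart}
(x,y)=\big(\xi^r,\ \psi_E(\xi)+\xi^b\zeta\big).
\end{equation}
For any such \emph{chart} of $E$ one has $a_E=r+b$. If $q$ is prime to $p$, and $e=qr$, $\beta=qb$, $\psi(u)=\psi_E(u^q)$, then $\overline{\Cont^q(E)}$ is the closure of
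\[
T:=\{(u^e,\ \psi(u)+t^\beta h)\ :\ u,h\in k[[t]],\ \ord u=1\}.
\]
\end{lem}

\begin{proof}
At the generic point of $E$, the function $x$ is a unit times the $r$-th power of a local equation. Hence any extension of $\nu_E$ to $k(\xi,y)$, where $\xi^r=x$, is given by a divisor $E'$ with local equation $\xi$ on a surface $S'$ which is \'etale over a model of $E$.

Put $y_0=y$. As long as $y_i$ restricts to a constant $c_i$ on $E'$, put $y_{i+1}=(y_i-c_i)/\xi$. Since $dx\wedge dy=r\xi^{r-1+i}d\xi\wedge dy_i$, the process stops at some function $\zeta=y_b$. This gives \eqref{eq:chart}.

The map $(\xi,\zeta)$ from $S'$ to the plane is birational and does not contract $E'$, so it is an isomorphism near the generic point of $E'$. Thus $a_E=r+b$. Moreover, the arcs meeting $E$ with multiplicity $q$ at a general point are the images of the arcs with $\ord\xi=q$ and $\zeta(0)$ general. For these we may write $\xi=u^q$.
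\end{proof}

Conversely, if $\psi_E\neq0$ and $r$ is prime both to $p$ and to $\ord\psi_E$, then \eqref{eq:chart} defines a divisorial valuation with value group $\ZZ$. It is therefore the chart of a prime divisor.

Until the end of Section \ref{sec:suf} we work under the hypotheses of Theorem \ref{theo:arc}. We choose $x$ with $\nu_E(x)=m_E$. Subtracting from $y$ a polynomial in $x$, we arrange that
\[
\varphi(x):=\psi(x^{1/e})=\sum_\lambda c_\lambda x^\lambda
\]
has no integral exponent. If $\varphi=0$, then $\oT=\{\ord x\geq e,\ \ord y\geq\beta\}$, which is the assertion of the theorem. So we assume that $\varphi\neq0$, and we put
\[
\alpha=\frac mn\quad(m>n\geq2\text{ coprime}),\qquad A=e+\beta,\qquad\delta=\beta-e\alpha\geq1.
\]
Note that $n$ divides $e$.

\begin{lem}\label{lem:sym}
After exchanging $x$ and $y$, the set $T$ has again the form of Lemma \ref{lem:chart}, with $(e,\beta,\alpha)$ replaced by $(e\alpha,\,A-e\alpha,\,1/\alpha)$. The numbers $A$ and $\delta$ are unchanged. In particular, membership in $T$ depends only on an arc modulo $t^A$.
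\end{lem}

\begin{proof}
Write $\psi=\chi^{e\alpha}$ with $\chi\in k[[u]]$ of order one. Then $(x,y)\in T$ if and only if $x=u^e$ and $y=v^{e\alpha}$ for series $u,v$ of order one such that $v\equiv\chi(u)\bmod t^{\delta+1}$. This description is symmetric, as $\chi$ is invertible for composition.
\end{proof}

\subsection{The contact with $\varphi$}

Let $x,y$ be elements of a field extension of $k$ carrying a valuation $w$ which is trivial on $k$. Assume that $0<X:=w(x)<\infty$. Extend $w$ to the $e$-th roots of $x$ and put
\[
D:=\max_{u^e=x}w(y-\psi(u)),\qquad\kappa:=D/X,\qquad\tau:=\max\{\kappa,\alpha\},\qquad
L:=D+\min\{X,D/\alpha\}.
\]
For an arc, with $w=\ord$, we have $X=M(\gamma)$, and condition (b) reads $L(\gamma)>A$.

Since $w(\psi(u))=\alpha X$, either $w(y)=\alpha X$ and $\kappa\geq\alpha$, or $D=\min\{w(y),\alpha X\}$. In both cases
\begin{equation}\label{eq:L}
L=(1+\tau)\min\{X,\ w(y)/\alpha\}.
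\end{equation}

Write $\prod_{u^e=x}(v+y-\psi(u))=\sum_jg_j(x,y)v^j$, where $g_j\in k[x,y]$, and put $f:=g_0$. If $f(x,y)\neq0$, the Newton polygon gives
\begin{equation}\label{eq:newton}
D=\max_{j\geq1}\ \frac{w(f)-w(g_j)}{j}.
\end{equation}
This formula holds for valuations of any rank.

We call a root $u$ \emph{maximal} if it realizes $D$. For an $e$-th root of unity $\theta$, let $\lambda_\theta$ be the least exponent $\lambda$ of $\varphi$ with $\theta^{e\lambda}\neq1$, or $\infty$ if there is none. Then $w(\psi(\theta u)-\psi(u))=\lambda_\theta X$. Hence, for a maximal root $u$,
\begin{equation}\label{eq:conj}
w(y-\psi(\theta u))=X\min\{\kappa,\lambda_\theta\},\qquad
w(f)=X\sum_{\theta^e=1}\min\{\kappa,\lambda_\theta\}.
\end{equation}

\section{The obstruction to adjacency}\label{sec:nec}

In this section we prove that the conditions of Theorem \ref{theo:arc} are necessary. We regard a wedge as a map defined on a non-archimedean disc, and show that $L$ is concave along every chain of subdiscs.

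Let $\gamma\in\oT$. Clearly $M(\gamma)\geq e$. We assume that $D(\gamma)<\beta$, and we have to prove that $L(\gamma)>A$. Observe that
\begin{equation}\label{eq:ordf}
\ord f(\gamma)\leq eD(\gamma)<e\beta.
\end{equation}
Let $K$ be an algebraic closure of $k((s))$, with its valuation $w$, and fix a compatible system of powers $s^r$, $r\in\QQ$. By \eqref{eq:newton}, terms of high order do not affect $D(\gamma)$ or $L(\gamma)$. By curve selection in a space of jets, we may thus assume that $\gamma$ is the reduction modulo $s$ of a wedge $(x,y)$, where $x,y\in t\,k[[s]][t]$, which belongs to $T$ as an arc over $K$. We regard $f$ and the $g_j$ as elements of $K[t]$.

\subsection{The valuations attached to discs}

For $t_0\in K$ with $w(t_0)>0$, and for real $\rho>0$, consider the Gauss valuation
\[
w_{t_0,\rho}\Big(\sum_i h_i(t-t_0)^i\Big)=\min_i\,\{w(h_i)+i\rho\}.
\]
It gives values of $X,D,\kappa,\tau,L$, which we view as functions of $\rho$. For a nonzero polynomial $g$, the function $w_{t_0,\rho}(g)$ is concave. By \eqref{eq:newton}, the functions $X,D,L$ are positive, continuous and piecewise affine, with finitely many pieces and rational coefficients. We denote right and left derivatives by $L'_+$ and $L'_-$.

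Fix a rational $\rho$. The valuation $w_B=w_{t_0,\rho}$ depends only on the disc $B=\{t\in K:w(t-t_0)\geq\rho\}$. Its residue field is $k(z)$, where $z$ is the class of $(t-t_0)/s^\rho$. Extend $w_B$ to the $e$-th roots of $x$, and write $\bar g$ for the residue of $g/s^{w_B(g)}$. If $g\in K[t]$, then $\bar g\in k[z]$, and the right and left derivatives of $w_{t_0,\rho}(g)$ are $\ord_0\bar g$ and $\deg\bar g$.

The points $z_0\in k$ correspond to the maximal open subdiscs of $B$, and $\ord_{z_0}\bar g$ counts the roots of $g$ in the subdisc. We write $\partial_{z_0}$ for the right derivative computed with a center in that subdisc.

Suppose now that $\kappa\geq\alpha$ at $B$. Fix a maximal root $u$. By \eqref{eq:conj}, the maximal roots are the $\theta u$ with $\theta$ in the group $G=\{\theta:\lambda_\theta\geq\kappa\}$. Put $i=e\kappa$ and $c=c_\kappa$, where $c=0$ if $\kappa$ is not an exponent of $\varphi$. The element
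\[
Z=y-\sum_{\lambda<\kappa}c_\lambda u^{e\lambda}
\]
is the same for all maximal roots. Let $R$ be the residue of $Z/s^D$. The residue of $(y-\psi(\theta u))/s^D$ is
\[
\Delta_\theta=R-c\,(\theta\bar u)^i\neq0\qquad(\theta\in G).
\]
The residue extension of $K(t,u)/K(t)$ is Galois, because $e$ is prime to $p$. Its automorphisms are induced by automorphisms preserving $w_B$, and these permute the maximal roots. Therefore $R\in k(z)$. Moreover,
\begin{equation}\label{eq:fbar}
\bar f=\mathrm{const}\cdot\bar u^{\,j}\prod_{\theta\in G}\Delta_\theta,
\qquad j=\sum_{\theta\notin G}e\lambda_\theta,\qquad\bar u^e=\bar x.
\end{equation}
As $\bar f$ is a polynomial, \emph{every pole of $R$ in $k$ is a root of $\bar x$}.

Choose extensions of $\ord_{z_0}$ and of $\ord_\infty=-\deg$ to the residue field of $K(t,u)$. Applying \eqref{eq:newton} to the rank two valuations $g\mapsto(w_B(g),\ord_{z_0}\bar g)$, for $z_0\in k\cup\{\infty\}$, we get
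\begin{equation}\label{eq:slopes}
\partial_{z_0}D=\max_{\theta\in G}\ord_{z_0}\Delta_\theta,\qquad
D'_-=\min_{\theta\in G}\deg\Delta_\theta.
\end{equation}

When $c\neq0$, we introduce the Wronskian
\begin{equation}\label{eq:omega}
\omega:=z\Big(\bar x\,\frac{dR}{dz}-\kappa R\,\frac{d\bar x}{dz}\Big)
=\bar x\,\bar u^i\cdot z\frac{d}{dz}\Big(\frac{\Delta_\theta}{\bar u^i}\Big)\qquad(\theta\in G).
\end{equation}

\begin{lem}\label{lem:sep}
If $c\neq0$ and $\omega=0$, then $\kappa$ is constant near $\rho$.
\end{lem}

\begin{proof}
The function $\phi=R/\bar u^i$ has zero derivative. It is enough to show that it is constant. Indeed, each $\Delta_\theta$ is then a constant multiple of $\bar u^i$, and \eqref{eq:slopes} gives $D'_\pm=\kappa X'_\pm$. If $p=0$ there is nothing more to prove.

Let $p>0$. By \eqref{eq:fbar} and \eqref{eq:conj},
\[
\Phi:=\prod_{\theta\in G}(\phi-c\,\theta^i)=\mathrm{const}\cdot\bar f/\bar u^{\,j'},
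\qquad j'=j+i|G|=e\,w_B(f)/X.
\]
The function $\Phi$ is invariant under $\bar u\mapsto\theta\bar u$ for $\theta\in G$, so it lies in $k(z)$. Hence $\bar u^{\,j'}$ is a polynomial in $z$, of degree $w_B(f)\deg\bar x/X$. The valuations of $x$ and $f$ are concave and positive functions of $\rho$, so $\rho\deg\bar x\leq X$ and $\rho\deg\bar f\leq w_B(f)$. Thus $\Phi$ has degree at most $w_B(f)/\rho$.

The coefficient of index $\ord f(\gamma)$ in the expansion of $f$ at $t_0$ has valuation zero. So $w_B(f)/\rho\leq\ord f(\gamma)<p$, by \eqref{eq:ordf}. A rational function with zero derivative and degree less than $p$ is constant. Therefore $\Phi$ is constant, and so is $\phi$.
\end{proof}

\subsection{Concavity}

\begin{lem}\label{lem:local}
Let $\rho$ be rational. If $\kappa(\rho)>\alpha$, assume that $\partial_{z_0}L>0$ for every root $z_0\neq0$ of $\bar x$. Then, at $\rho$:
\begin{enumerate}
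\item $L'_+\leq L'_-$;
\item $L'_+<L'_-$ if $\tau$ is constant immediately to the left of $\rho$ but not to the right;
\item $L'_->0$ if $\kappa(\rho)=\alpha$ and $\tau$ is not constant near $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\tau$ is constant near $\rho$, then $L$ is concave there by \eqref{eq:L}. Assume that it is not. Then $\kappa(\rho)\geq\alpha$.

If $\kappa(\rho)>\alpha$, then $L=X+D$ near $B$. Let $z_0\neq0$ be a root of $\bar x$. The hypothesis and \eqref{eq:slopes} give $\ord_{z_0}(\bar x\Delta_\theta)>0$ for some $\theta$, whence $\ord_{z_0}(\bar xR)>0$. So $\bar xR$ is a Laurent polynomial which vanishes at every nonzero root of $\bar x$. If $\kappa(\rho)=\alpha$, then $Z=y$, and $R$ is a polynomial.

\emph{The case $c=0$.} Here $\kappa(\rho)>\alpha$ and $\Delta_\theta=R$, so
\[
L'_+=\ord_0(\bar xR)\leq\deg(\bar xR)=L'_-.
\]
If equality holds, then $\bar xR$ is a monomial. In that case $\bar x$ has no nonzero root, so both $\bar x$ and $R$ are monomials. Then $X$ and $D$ are affine near $\rho$, and $\tau=D/X$ cannot be constant on one side only. This proves (1) and (2).

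\emph{The case $c\neq0$.} By the above and Lemma \ref{lem:sep}, $\omega$ is a nonzero Laurent polynomial. It lies in $zk[z]$ if $\kappa(\rho)=\alpha$. The places above $0$ and $\infty$ are tamely ramified. At these places the operator $z\,d/dz$ therefore does not lower orders, and it strictly raises the order of a unit. Also, $L\leq X+D$, with equality at $\rho$. Using \eqref{eq:slopes} and \eqref{eq:omega} we obtain
\begin{equation}\label{eq:chain}
L'_+\leq(X+D)'_+\leq\ord_0\omega\leq\deg\omega\leq(X+D)'_-\leq L'_-.
\end{equation}
This proves (1) and (3).

Suppose that $\tau$ is constant to the left of $\rho$. If $\kappa$ is constant there too, then some $\Delta_\theta/\bar u^i$ is a unit at infinity, by \eqref{eq:slopes}. The fourth inequality of \eqref{eq:chain} is then strict. Otherwise $\kappa<\alpha$ immediately to the left of $\rho$. There $L<X+D$, so the fifth inequality is strict. This proves (2).
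\end{proof}

\begin{prop}\label{prop:concave}
If $\kappa>\alpha$ at $B$, then $\partial_{z_0}L>0$ for every root $z_0$ of $\bar x$. Consequently Lemma \ref{lem:local} always applies, and $L$ is a concave function of $\rho$ for every center.
\end{prop}

\begin{proof}
We use induction on the number of distinct roots of $x$ in the open subdisc $U$ corresponding to $z_0$. Take one of these roots as the center $t_0$. For rational $\rho'>\rho$, the nonzero roots of the reduction of $x$ at $(t_0,\rho')$ correspond to open discs contained in $U\setminus\{t_0\}$. These discs contain fewer distinct roots of $x$ than $U$ does. By induction, Lemma \ref{lem:local} applies at every such $\rho'$. Thus $L$ is concave on $[\rho,\infty)$. Being positive, it is nondecreasing there.

Suppose that $\partial_{z_0}L\leq0$. Then $L$ is constant on $[\rho,\infty)$. Since $x(t_0)=0$, we have $X\to\infty$, and so $\kappa\leq L/X\to0$. Let $\rho_1>\rho$ be the first value at which $\kappa=\alpha$. It is rational, and Lemma \ref{lem:local}(3) gives $L'_-(\rho_1)>0$. This is a contradiction.
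\end{proof}

\begin{proof}[Proof of the necessity in Theorem \ref{theo:arc}]
Take $t_0=0$. For $g\in k[x,y]$ and small $\rho$, one has $w_{0,\rho}(g)=\rho\ord g(\gamma)$ if $g(\gamma)\neq0$. If $g(\gamma)=0$, then $w_{0,\rho}(g)/\rho\to\infty$ as $\rho\to0$. By \eqref{eq:newton}, for small $\rho$ we get
\[
L(\rho)=\rho L(\gamma),\qquad\tau(\rho)=\max\{\alpha,\ D(\gamma)/M(\gamma)\}<\beta/e.
\]
As $\rho\to\infty$, the quotient $w_{0,\rho}(g)/\rho$ tends to the order of $g$ along the generic arc, which lies in $T$. Hence $X/\rho\to e$ and $\lim D/\rho\geq\beta$. It follows that $\lim L/\rho\geq A$ and $\lim\tau\geq\beta/e$.

So $\tau$ is constant near $0$, but it is not constant. At the right end of its first interval of constancy, the slope of $L$ drops strictly, by Lemma \ref{lem:local}(2). Since $L$ is concave, its initial slope $L(\gamma)$ is strictly larger than its final slope, which is at least $A$.
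\end{proof}

\section{The construction of wedges}\label{sec:suf}

In this section we prove that the conditions of Theorem \ref{theo:arc} are sufficient. We use the following observation.

\medskip
$(*)$ \emph{Let $(x,y)$ be an arc and let $u\in k((\sigma))[[t]]$ have order one. Suppose that all the coefficients of $u^e$, and those of $\psi(u)$ in degrees less than $\beta$, lie in $k[[\sigma]]$ and reduce to the corresponding coefficients of $x$ and $y$. Then $(x,y)\in\oT$.}
\medskip

Indeed, replace the coefficients of $\psi(u)$ in degrees $\geq\beta$ by those of $y$. This gives a wedge with generic arc in $T$ and special arc $(x,y)$.

\subsection{Davenport--Zannier polynomials}

We need two known results.

The first is due to Zannier \cite[Theorem 1]{Zan}; see also \cite[Section 3]{PZ}. Consider two partitions of an integer $S$, with $l$ parts in total. Suppose that $l\leq S+1$ and that the greatest common divisor of all the parts is $1$. Then there are coprime monic polynomials $U,V\in\CC[z]$ of degree $S$, whose root multiplicities are the two partitions, such that $\deg(U-V)=S+1-l$.

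The second is a consequence of Grothendieck's description of the prime-to-$p$ fundamental group \cite[XIII, Corollary 2.12]{SGA}. Given a connected complex cover of $\mathbb P^1$ of degree $S$, branched only over $0,1,\infty$, there is one over $k$ with the same ramification indices if $p=0$ or $p>S$.

\begin{lem}\label{lem:DZ}
Let $m,n\geq2$ be coprime, in either order, and let $d\geq1$ and $d'\geq0$ satisfy $nd'<md$. Assume that $p=0$, or that $p>md$ and $p\nmid n$. For $P=1+a_1z+\dots+a_dz^d$, write $P^{m/n}=\sum_jr_j(a)z^j$. There is a point $a^0\in k^d$ at which
\[
r_{d'+1}=\dots=r_{d'+d-1}=0,\qquad r_{d'+d}\neq0,\qquad a_d\neq0,
\]
and at which both maps $(r_{d'+1},\dots,r_{d'+d-1},r_{d'+d})$ and $(r_{d'+1},\dots,r_{d'+d-1},a_d)$ are \'etale. Either $r_{d'+d}(a^0)$ or $a^0_d$ may be given any nonzero value.
\end{lem}

\begin{proof}
We first find coprime polynomials $P,Q$ of degrees $d,d'$, with constant term $1$, such that $P^m/Q^n-1$ has order exactly $d+d'$ at $0$. If $d'=0$, take $P=1+z^d$. Otherwise apply Zannier's theorem to the partitions $(m,\dots,m)$ and $(n,\dots,n,md-nd')$ of $md$. It applies because $d\leq md/2$ and $d'<md/2$. The function $U/V$ takes the value $1$ at infinity with multiplicity $d+d'$. By the Riemann--Hurwitz formula it is branched only over $0,1,\infty$. So a rational function with the same ramification exists over $k$. Move the $1$-point of multiplicity $d+d'$ to $0$, and the pole of order $md-nd'$ to $\infty$. The function then has the required form $P^m/Q^n$.

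We get $P^{m/n}=Q+rz^{d+d'}+\cdots$ with $r\neq0$. This defines $a^0$, and rescaling $z$ gives the last assertion.

Let $\dot P$, with $\deg\dot P\leq d$ and $\dot P(0)=0$, be a tangent vector killed by the first map. Then $\frac mnP^{m/n-1}\dot P\equiv\dot Q\bmod z^{d+d'+1}$ for some polynomial $\dot Q$ of degree at most $d'$. Multiplying by $P$ gives $\frac mnQ\dot P\equiv P\dot Q$. This is an equality, since both sides have degree at most $d+d'$. Thus $P$ divides $\dot P$, which forces $\dot P=0$. So the first map is \'etale. The common kernel of the differentials of its first $d-1$ components is then the line spanned by $z\,dP/dz$. The differential of $a_d$ does not vanish on this line, so the second map is \'etale too.
\end{proof}

\subsection{Arcs whose coordinates have large orders}

\begin{prop}\label{prop:mono}
Every arc with $(1+\alpha)\min\{\ord x,\ \ord y/\alpha\}>A$ belongs to $\oT$.
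\end{prop}

\begin{proof}
By Lemma \ref{lem:sym} we may assume that the minimum is $\ord x$, provided that we do not use the inequality $\alpha>1$. Let $d$ be the least integer greater than $\delta/(1+\alpha)$, and put $M=e+d$ and $d'=\delta-d$. Then $M$ is the least integer greater than $A/(1+\alpha)$, and $0\leq d'<d\alpha$.

Whether or not the coordinates were exchanged, $md\leq\max\{m,n\}+\delta\min\{m,n\}$. In terms of the original values of $e$ and $\beta$, this gives $md\leq e\beta$, and we also have $M\leq\beta$. So Lemma \ref{lem:DZ} applies and $M$ is prime to $p$. As $\oT$ is closed and stable under reparametrization, it suffices to prove that $(t^M,\eta)\in\oT$ for a general series $\eta=\sum_{i\geq M\alpha}\eta_it^i$.

Put $s=\sigma^e$, $t=sz$ and $u=\sigma^MzP(z)^{1/e}$, with $P$ as in Lemma \ref{lem:DZ}. Then
\[
u^e=t^e\,(s^d+a_1s^{d-1}t+\dots+a_dt^d),\qquad
\psi(u)=s^{M\alpha}\sum_iH_i(a,\sigma)z^i,
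\]
where the $H_i$ are polynomials and $H_i(a,0)=c_\alpha r_{i-e\alpha}(a)$. Consider the system
\[
a_d=1,\qquad H_i(a,\sigma)=\eta_is^{i-M\alpha}\quad(\beta-d<i<\beta),
\]
where the right-hand side is zero if $i<M\alpha$. The indices $i-e\alpha$ run from $d'+1$ to $d'+d-1$. At $\sigma=0$, the right-hand sides of the equations in $H_i$ vanish, except possibly one which equals $\eta_{M\alpha}$. \'Etale maps are open, so for general $\eta$ Lemma \ref{lem:DZ} provides a solution at $\sigma=0$ with invertible Jacobian. Hensel's lemma lifts it to a solution $a\in k[[\sigma]]^d$.

Now $u^e$ reduces to $t^M$. The coefficient of $t^i$ in $\psi(u)$ is $s^{M\alpha-i}H_i$. It equals $\eta_i$ for $\beta-d<i<\beta$. It reduces to $0=\eta_i$ for $i\leq\beta-d$, because $\beta-d=e\alpha+d'<M\alpha$. We conclude by $(*)$.
\end{proof}

\subsection{Arcs which share the first Puiseux term}

For the remaining arcs, we place the extra zeros of $x$ in a small cluster around $t=-s$. The polar part of $\varphi(x)$ at that cluster will supply the coefficients we need.

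\begin{prop}\label{prop:trunk}
Let $\gamma$ be an arc whose invariants $M=M(\gamma)$ and $D=D(\gamma)$ satisfy $M>e$ and $M+M\alpha\leq A<M+D$. Then $\gamma\in\oT$.
\end{prop}

\begin{proof}
\emph{1. Normal form of the arc.} Put $d=M-e$, so that $M\alpha\leq\beta-d<D$. Then $\ord y=M\alpha$. Hence $d\alpha$ is an integer and $d\geq n\geq2$. Since $M<\beta$, we can reparametrize $\gamma$ so that $x=t^M$ and $t^{M/e}$ is a maximal root.

Let $\mu$ be the least among the number $(\beta-d+1)/M$ and the exponents $\lambda$ of $\varphi$ with $M\lambda\notin\ZZ$. Every such exponent satisfies $M\lambda\geq D$. If $D$ is finite and not an integer, equality holds for one of them. It follows that
\[
M\alpha\leq\beta-d<M\mu\leq\min\{D,\ \beta-d+1\}.
\]
Therefore $y=\sum_{\lambda<\mu}c_\lambda t^{M\lambda}+\eta(t)$, where the $M\lambda$ are integers and $\eta=\sum_{i\geq M\mu}\eta_it^i$. Since $\oT$ is closed, we may assume that $\eta$ is general.

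\emph{2. The family.} Put $s=\sigma^{e(d\alpha+d-1)}$ and $\varepsilon=\sigma^{eM(\mu-\alpha)}$. Both are positive integral powers of $\sigma$, and
\begin{equation}\label{eq:scale}
s^{M\mu}=s^{M\alpha}\varepsilon^{d\alpha+d-1}.
\end{equation}
With $P$ as in Lemma \ref{lem:DZ} and $t=sz$, set
\[
u=s^{M/e}\,z\,(1+z)^{d/e}\,P\Big(\frac{\varepsilon}{1+z}\Big)^{1/e}\ \in\ \Lambda[[z]],
\qquad\Lambda:=k[a][[\sigma]].
\]
Then $u^e=t^e\big((t+s)^d+\sum_{j\geq1}a_j(s\varepsilon)^j(t+s)^{d-j}\big)$ reduces to $t^M$ modulo $\sigma$. Writing $P(z)^\lambda=\sum_jr_{\lambda,j}(a)z^j$, we have
\begin{equation}\label{eq:expand}
u^{e\lambda}=s^{M\lambda}\sum_{j\geq0}r_{\lambda,j}(a)\,\varepsilon^j\,z^{e\lambda}(1+z)^{d\lambda-j}.
\end{equation}

For the exponents $\lambda<\mu$, the number $d\lambda$ is an integer. We split each term of \eqref{eq:expand} into a polynomial and a polar part at $z=-1$. The $j$-th polynomial has degree at most $M\lambda-j$. So the polynomial part of $u^{e\lambda}$, written in the variable $t$, has coefficients in $\Lambda$ and reduces to $t^{M\lambda}$. The polar term $(1+z)^{-l}$ occurs only for $j\geq d\lambda+l$. Hence the polar part of $\sum_{\lambda<\mu}c_\lambda u^{e\lambda}$ is
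\[
\Pi=s^{M\alpha}\varepsilon^{d\alpha}\sum_{l\geq1}\frac{\varepsilon^l\pi_l}{(1+z)^l},
\qquad\pi_l\in\Lambda,\quad\pi_l\equiv(-1)^{e\alpha}c_\alpha\,r_{d\alpha+l}(a)\bmod\sigma.
\]
The other terms of $\varphi$ are collected in
\[
\Gamma:=\eta(sz)-\sum_{\lambda\geq\mu}c_\lambda u^{e\lambda}=s^{M\mu}\big(\Gamma_0+O(\sigma)\big),
\qquad\Gamma_0=\eta_{M\mu}z^{M\mu}-c_\mu z^{e\mu}(1+z)^{d\mu}.
\]
Here the terms which do not exist are omitted. Thus $\psi(u)-y$ is the sum of $\Pi-\Gamma$ and of a polynomial in $t$ which reduces to zero.

Let $I=\{\beta-d+1,\dots,\beta-1\}$. It suffices to find $a\in k[[\sigma]]^d$ such that
\begin{equation}\label{eq:goal}
\text{$\Pi$ is divisible by $s^{M\mu}$, and $\Pi-\Gamma$ has no term $z^i$ with $i\in I$.}
\end{equation}
Indeed, for $i\leq\beta-d$ the coefficient of $t^i$ in $\Pi-\Gamma$ is then divisible by the positive power $s^{M\mu-i}$, and $(*)$ applies.

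\emph{3. Interpolation.} The coefficients of a linear combination of $(1+z)^{-1},\dots,(1+z)^{-(d-1)}$ satisfy a linear recurrence of order $d-1$ whose extreme coefficients are $1$. If $d-1$ consecutive ones vanish, then all do. So for each $g\in k[[z]]$ there is a unique combination $\sum_{l=1}^{d-1}\ell_l(g)(1+z)^{-l}$ which has the same coefficients as $g$ in the degrees of $I$. The number $\ell_{d-1}(g)$ is, up to sign, the coefficient of $z^{\beta-1}$ in $(1+z)^{d-2}g$. To see this, note that both depend only on the coefficients of $g$ indexed by $I$, and compare them on the functions $(1+z)^{-l}$.

We claim that $\ell_{d-1}(\Gamma_0)\neq0$. If $M\mu=\beta-d+1$, this holds because $\eta_{M\mu}$ is general. Otherwise $\beta-d<M\mu<\beta-d+1$, the number $\mu$ is an exponent of $\varphi$, and
\[
\ell_{d-1}(\Gamma_0)=\pm c_\mu\binom{d\mu+d-2}{\beta-1-e\mu}.
\]
In this case $\beta-e\mu<d\mu+d<\beta-e\mu+1$. So the factors of the numerator of the binomial coefficient lie in $\frac1e\ZZ$ and strictly between $0$ and $\beta$. They are nonzero in $k$, and the claim follows.

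\emph{4. Solving the equations.} Extend the $\ell_l$ to $\Lambda[[z]]$ linearly. The second condition of \eqref{eq:goal} says that $\ell_l(\Pi)=\ell_l(\Gamma)$ for $1\leq l\leq d-1$. Dividing by $s^{M\alpha}\varepsilon^{d\alpha+l}$ and using \eqref{eq:scale}, we obtain the following equations, whose terms lie in $\Lambda$:
\begin{equation}\label{eq:system}
\pi_l+O(\varepsilon^{d-l})=\varepsilon^{d-1-l}\big(\ell_l(\Gamma_0)+O(\sigma)\big),\qquad1\leq l\leq d-1.
\end{equation}
Modulo $\sigma$ they become
\[
r_{d\alpha+1}=\dots=r_{d\alpha+d-2}=0,\qquad(-1)^{e\alpha}c_\alpha\,r_{d\alpha+d-1}=\ell_{d-1}(\Gamma_0).
\]
Since $d(1+\alpha)\leq\delta$, we have $md<n\delta<e\beta$. Lemma \ref{lem:DZ}, with $d'=d\alpha-1$, gives a solution of this system at which the Jacobian has rank $d-1$. By Hensel's lemma, \eqref{eq:system} has a solution $a\in k[[\sigma]]^d$. For this solution $\varepsilon^l\pi_l$ is divisible by $\varepsilon^{d-1}$ for every $l\geq1$. By \eqref{eq:scale}, $\Pi$ is divisible by $s^{M\mu}$. This proves \eqref{eq:goal}.
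\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{theo:arc}]
Let $\gamma$ satisfy $M\geq e$ and one of (a), (b). If $M=e$, then either condition gives $D\geq\beta$, and so $\gamma\in T$. Assume that $M>e$. Then (a) implies (b), because $\beta/\alpha>e$. So $L(\gamma)>A$.

If $x=0$ or $\tau=\alpha$, then $L(\gamma)=(1+\alpha)\min\{\ord x,\ord y/\alpha\}$, and Proposition \ref{prop:mono} applies. Otherwise $D>M\alpha=\ord y$ and $L(\gamma)=M+D$. In that case Proposition \ref{prop:mono} applies if $M+M\alpha>A$, and Proposition \ref{prop:trunk} applies if $M+M\alpha\leq A$.
\end{proof}

\section{Consequences and examples}\label{sec:cons}

In this section we deduce Theorem \ref{theo:div}, discuss the conjectures of \cite{FPP}, and prove Theorem \ref{theo:p}.

\subsection{Inclusions of maximal divisorial sets}\label{sec:div}

Given $E$ and $F$, choose the coordinate $x$ so that $\nu_E(x)=m_E$ and $\nu_F(x)=m_F$. By \eqref{eq:newton}, the number
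\[
\kappa(E,F):=\min\{D(\gamma)/M(\gamma),\ b_E/m_E\}
\]
is constant for general $\gamma\in\Cont^1(F)$. It is the order of coincidence of $\gamma$ with a general curvetta $y=\varphi(x)+cx^{b_E/m_E}$ of $E$. This definition does not require $F$ to have a Puiseux series.

\begin{proof}[Proof of Theorem \ref{theo:div}]
Apply Theorem \ref{theo:arc}, with $q=1$, to a general $\gamma\in\Cont^1(F)$. Then $M=m_F$ and $m_F\kappa=\min\{D,\,M\beta/e\}$. So the two conditions $M\geq e$ and $D\geq\beta$ together are equivalent to $m_F\kappa\geq\beta$. This gives (1).

Let $E$ be non-toric. If $\kappa=\beta/e$, both theorems give the condition $M\geq e$. If $\kappa<\beta/e$, then $D=m_F\kappa$. In that case each of (a) and (b) forces $M>e$, and (a) implies (b). Condition (b) is the inequality in (2).
\end{proof}

The same proof decides every inclusion $\overline{\Cont^{q'}(F)}\subset\overline{\Cont^q(E)}$, for $p=0$ or $p>q^2m_Eb_E$. One replaces $m_F$ by $q'm_F$, and multiplies $m_E,b_E,a_E$ by $q$.

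\begin{cor}
If $p=0$ or $p>m_Eb_E$, the Nash adjacency $\oN_F\subset\oN_E$ depends only on the combinatorial type of $(E,F)$.
\end{cor}

\begin{proof}
The types of $E$ and $F$ determine $m_E,a_E,m_F$ and the characteristic exponents of the curvettas of $E$. Hence they determine whether $E$ is toric and, if it is not, the value of $\alpha$. Apply \eqref{eq:conj} to the series $\varphi(x)+cx^{b_E/m_E}$. It shows that the intersection number of general curvettas of $E$ and $F$ is a strictly increasing function of $\kappa(E,F)$, and this function depends only on the previous data. By Noether's formula, the intersection number is determined by the type of the pair.
\end{proof}

\subsection{The two conjectures of \cite{FPP}}\label{sec:conj}

Here $k=\CC$. Let $O_0,O_1,\dots$ be the points blown up to obtain $E$, where $O_0$ is the origin. Suppose that $O_i$ is free, with $i\geq1$, and let $H$ be the divisor on which it lies. Let $\mathcal E$ be the set of divisors which have the type of $E$ and share $O_0,\dots,O_{i-1}$ with it.

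Conjecture 1 of \cite{FPP} predicts that $\bigcap_{E'\in\mathcal E}\oN_{E'}=\overline{\Cont^q(H)}$ for some $q$, and asks for the value of $q$. We follow the indexing of the remark which comes after it there.

\begin{cor}\label{cor:c1}
The conjecture holds for $i=1$. In that case $q=b_E$ if $E$ is toric, and otherwise
\[
q=\Big\lfloor\frac{\alpha\,a_E}{1+\alpha}\Big\rfloor+1.
\]
It is false in general.
\end{cor}

\begin{proof}
For $i=1$, the set $\overline{\Cont^q(H)}$ consists of the arcs of multiplicity at least $q$. Let $\gamma$ have multiplicity $q'$. With respect to every $E'\in\mathcal E$ we have $M\geq q'$ and $D\geq q'$. Moreover $D=q'$ if $\gamma$ is transverse to the curvettas of $E'$, and such an $E'$ exists. By Theorem \ref{theo:arc}, $\gamma$ lies in the intersection if and only if $q'\geq b_E$ in the toric case, and if and only if $q'(1+1/\alpha)>a_E$ in the other case.

Now let $H$ be the toric divisor of weights $(2,3)$, and let $E$ be obtained by blowing up a free point of $H$. The divisors of $\mathcal E$ have charts $(\xi^2,c\,\xi^3+\xi^4\zeta)$ with $c\neq0$. Their maximal divisorial sets are given by $\ord x\geq2$, $\ord y\geq3$ and $y_3^2=c^2x_2^3$, where $x_j,y_j$ are the coefficients of the arc. The intersection is $\{\ord x\geq3,\ \ord y\geq4\}$. This differs from $\overline{\Cont^q(H)}=\{\ord x\geq2q,\ \ord y\geq3q\}$ for every $q$.
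\end{proof}

Suppose next that $F$ shares exactly $O_0,\dots,O_{i-1}$ with $E$, and that its next point is also free. Define $\mathcal F$ in the same way as $\mathcal E$. The following statement is Conjecture 2 of \cite{FPP}, with its inclusions read as non-strict.

\begin{cor}
One has $\oN_F\subset\oN_E$ if and only if, for some $q$,
\[
\bigcup_{F'\in\mathcal F}\oN_{F'}\ \subset\ \overline{\Cont^q(H)}\ \subset\ \bigcap_{E'\in\mathcal E}\oN_{E'}.
\]
One may take $q=m_F/m_H$.
\end{cor}

\begin{proof}
The condition is clearly sufficient. A general arc of $\oN_{F'}$ meets $H$ at a free point, with multiplicity $q=m_F/m_H$. So the first inclusion always holds for this $q$. An arc of $\Cont^q(H)$ which avoids the center of $E'$ on $H$ has multiplicity $m_F$, and its contact exponent with $E'$ is $b_H/m_H$. The same two numbers occur for a general arc of $\oN_F$ with respect to $E$. By Theorem \ref{theo:arc}, the second inclusion is equivalent to $\oN_F\subset\oN_E$.
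\end{proof}

\begin{ex}
Let $E$ be the last divisor of the minimal embedded resolution of a branch with characteristic sequence $(\beta_0,\dots,\beta_g)$, where $g\geq2$. Then $a_E=\beta_0+\beta_g$ and $\alpha=\beta_1/\beta_0$. If $F$ has contact order one with $E$, then
\[
\oN_F\subset\oN_E\quad\Longleftrightarrow\quad m_F>\frac{\beta_1(\beta_0+\beta_g)}{\beta_0+\beta_1}.
\]
For $(6,9,11)$ the condition is $m_F\geq11$. This explains the non-adjacency found in \cite{FPP} for $m_F=10$. It also shows that the integer $q$ of Corollary \ref{cor:c1} can exceed the bound $\beta_g-1$ announced there. For $m_F=\beta_1+1$, the adjacency fails exactly when $\beta_g\geq\beta_1+2$. This hypothesis, which holds for $(6,9,11)$, has to be added to the last proposition of \cite{FPP}.
\end{ex}

\subsection{Examples in small characteristic}

\begin{proof}[Proof of Theorem \ref{theo:p}]
(1) Put $n=2$ if $p$ is odd, and $n=3$ if $p=2$. Define $E$ and $F$ by the charts
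\[
E:\ (\xi^n,\ \xi^p+\xi^{2p+2}\zeta),\qquad F:\ (\xi^{2p+1},\ \xi^{2p}+\xi^{2p+2}\zeta).
\]
Let $F'$ be the image of $F$ under the automorphism $(x,y)\mapsto(x,y+x)$. It has the same type as $F$.

The curvettas of $F$ and $F'$ are tangent to $x=0$. If $p$ is odd, those of $E$ are tangent to $y=0$, so both contact orders are $1$. If $p=2$, the curvettas of $E$ are cusps of type $(2,3)$ tangent to $x=0$, and those of $F$ and $F'$ have type $(4,5)$. Both contact orders are then $3$. So $(E,F)$ and $(E,F')$ have the same combinatorial type.

By Lemma \ref{lem:chart}, $\oN_E$ is the closure of the set of arcs $(u^n,u^p+t^{2p+2}h)$. Since $u^p\in k[[t^p]]$, the coefficient of $t^{2p+1}$ in $y$ vanishes on $\oN_E$. The arc $(t^{2p+1},t^{2p}+t^{2p+1})$ belongs to $\oN_{F'}$. Hence $\oN_{F'}\not\subset\oN_E$.

On the other hand, put $v=st+t^2$ and consider the wedge
\[
x=v^n-t^{2n}+t^{2p+1},\qquad y=v^p.
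\]
Over $k((s))$ we have $x=v^n(1+O(t^2))$, so $x=u^n$ with $u=v(1+O(t^2))$. Then $u^p=y+O(t^{3p})$, and $3p\geq2p+2$. The special arc $(t^{2p+1},t^{2p})$ therefore lies in $\oN_E$. The set $\oN_E$ is stable under reparametrization and under adding multiples of $t^{2p+2}$ to $y$. By Lemma \ref{lem:chart}, it contains $\oN_F$.

(2) Let $m$ be the least odd integer such that $m\geq\sqrt p$. Put $\beta=(m^2+4m+1)/2$, and define $E$ by the chart $(\xi^2,\xi^m+\xi^\beta\zeta)$. As $m<\sqrt p+2$, we have $m_Eb_E=2\beta<p+8\sqrt p+13$. For $p\geq53$ we also have $(m+1)^2\leq2p$, that is, $\beta\leq m+p$.

Take $s=\sigma^2$ and $u=t(t+s)^{m/2}$, and let $j=(m^2-p)/2$, a non-negative integer. Then
\[
u^2=t^2(t+s)^m,\qquad u^m=t^m(t+s)^j(t^p+s^p)^{1/2}\equiv\sigma^pt^m(t+s)^j\bmod t^{m+p}.
\]
The observation $(*)$ does not use the bound on $p$, and it shows that $\gamma=(t^{m+2},0)$ belongs to $\oN_E$. But $D(\gamma)=m(m+2)/2<\beta$, and $L(\gamma)=(m+2)^2/2=\beta+\frac32<e+\beta$. So $\gamma$ satisfies neither (a) nor (b).
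\end{proof}

\end{document}
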